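\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp well-posedness for the fractional KdV equation]{Sharp well-posedness for the fractional KdV equation with low dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35A01, 35B30}
\keywords{Fractional KdV equation, energy space, global well-posedness.}

\begin{abstract}
We study the Cauchy problem on the line for
$$
u_t-|D|^\alpha u_x=(u^2)_x,\qquad 1/2<\alpha<1 .
$$
The dispersion is too weak to recover the derivative when a low frequency transports a high one. We treat these interactions with an oscillatory integral, and all the others with the resonance relation. This gives local well-posedness in $H^s(\R)$ for $s\ge\frac34(1-\alpha)$, with a flow that is Lipschitz in a weaker norm. We also show that this statement is false for $0\le s<\frac34(1-\alpha)$. In particular, the equation is globally well-posed in the energy space $H^{\alpha/2}(\R)$ for $\alpha\ge 3/5$, and $3/5$ is the exact threshold for this form of well-posedness. The range previously known was $\alpha>4/5$.
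\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
This paper deals with the real-valued solutions of the fractional KdV equation
\begin{equation}\label{eq}
u_t-|D|^\alpha u_x=(u^2)_x,\qquad (t,x)\in\R^2,\qquad D=-i\partial_x ,
\end{equation}
for $1/2<\alpha<1$. The equation is then $L^2$-subcritical, but less dispersive than the Benjamin--Ono equation ($\alpha=1$). Smooth solutions conserve
\begin{equation}\label{cons}
\int_\R u^2\qquad\text{and}\qquad\int_\R\Bigl(\frac12\bigl(|D|^{\alpha/2}u\bigr)^2+\frac13u^3\Bigr).
\end{equation}
Linares, Pilod and Saut \cite{LPS} raised the problem of well-posedness in the energy space $H^{\alpha/2}(\R)$, and the computations of Klein and Saut \cite{KS} suggest global existence for $\alpha>1/2$.

The main difficulty is that \eqref{eq} cannot be solved by Picard iteration in any Sobolev space \cite{MST}. One looks instead for a flow that is continuous in $H^s$ and Lipschitz in a norm of lower regularity. Local well-posedness was obtained for $s>\frac32-\frac{3\alpha}8$ in \cite{LPS}. Molinet, Pilod and Vento \cite{MPV1} reached $s>\frac32-\frac{5\alpha}4$, which contains the energy space for $\alpha>6/7$. The best result that we know of is their recent work \cite{MPV2}, which also covers the circle. In our range it requires $s>\max(1-\frac{3\alpha}4,\frac32(1-\alpha))$. It gives global well-posedness in the energy space for $\alpha>4/5$, and for smoother data when $\alpha>2/3$.

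We prove that the exact threshold on the line is
$$
s_\alpha:=\tfrac34(1-\alpha),
$$
endpoint included. The same expression, then nonpositive, occurs for stronger dispersion in the work of Herr \cite{H}, and in that of Ai and Liu \cite{AL}, who proved local well-posedness for $1\le\alpha\le2$ and $s>s_\alpha$.

We borrow one remark from the method by which Molinet and Wang \cite{MW} passed to the limit from the Kawahara to the KdV equation. They use different dispersive arguments in different frequency regions. Where a strong resonance relation holds, they exploit it through the remark that a solution whose nonlinearity is square integrable in space and time lies in a Bourgain space with one full derivative in time. In the remaining region they rely on the second derivative of the phase function, by means of the Koch--Tzvetkov argument \cite{KT}. The same remark is central in \cite{MV,MPV1}.

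For \eqref{eq} the phase function is $\omega(\xi)=\xi|\xi|^\alpha$, and the resonance function
$$
\Omega(\xi_1,\xi_2):=\omega(\xi_1)+\omega(\xi_2)-\omega(\xi_1+\xi_2)
$$
has size $|\xi|_{\min}|\xi|_{\max}^\alpha$. We bound the nonlinearity in $L^2_{tx}$ with the local smoothing and maximal function norms of Kenig, Ponce and Vega \cite{KPV1}. For $s\ge s_\alpha$, this bound allows us to divide by $\Omega$ in every interaction except the transport term $u_{\rm low}\partial_xu_{\rm high}$. We write the division as a normal form \cite{Sh}.

For the transport term, short time intervals would lose derivatives. We place the normal form in the exponent of a plane wave instead, as in Rytov's approximation in wave propagation. This is a variant of Tao's gauge transform \cite{T} and of its frequency dependent versions \cite{HIKK,AL}. The pairing of a gauge with a normal form, together with the use of the linearized equation, comes from Ifrim and Tataru \cite{IT} and is also used in \cite{AL}. Two facts let us go below $\alpha=1$. Our exponent leaves no error that is linear in $u$. Moreover, the linear estimates only require the exponent to be Lipschitz in $(t,x)$, and they require no regularity in $(t,x)$ of the amplitudes.

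\subsection{Main results}
A \emph{smooth solution} is one in $C^\infty_tH^\infty_x$. For $\varphi\in H^\infty(\R)$ we denote by $S(t)\varphi$ the smooth solution with initial datum $\varphi$.

\begin{theorem}\label{th1}
Let $3/5\le\alpha<1$ and $s\ge\alpha/2$. Smooth solutions of \eqref{eq} are global. For every $T>0$, the map $\varphi\mapsto S(\cdot)\varphi$ has a unique continuous extension from $H^s(\R)$ to $C([-T,T];H^s(\R))$. The resulting solutions conserve \eqref{cons}.
\end{theorem}

This follows from the conservation laws and the next local result.

\begin{theorem}\label{th2}
Let $1/2<\alpha<1$ and $R>0$. There exist $T,C>0$ such that $S(t)\varphi$ is defined for $|t|\le T$ whenever $\varphi\in H^\infty(\R)$ and $\|\varphi\|_{H^{s_\alpha}}\le R$. For every $s\ge s_\alpha$, the solution map has a unique continuous extension
$$
\{\varphi\in H^s(\R):\|\varphi\|_{H^{s_\alpha}}\le R\}\longrightarrow C([-T,T];H^s(\R)),
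$$
whose values solve \eqref{eq} in the sense of distributions. With $\sigma=\frac{1+\alpha}2$, it satisfies
\begin{equation}\label{lip}
\|\partial_x^{-1}(S(t)\varphi_1-S(t)\varphi_0)\|_{H^\sigma}\le C\|\partial_x^{-1}(\varphi_1-\varphi_0)\|_{H^\sigma},\qquad|t|\le T,
\end{equation}
whenever the right-hand side is finite.
\end{theorem}

The low frequency weight in \eqref{lip} is the one used in \cite{MPV1}. Below $s_\alpha$, no choice of $\sigma>0$ saves the statement.

\begin{theorem}\label{th3}
Let $1/2<\alpha<1$, $0\le s<s_\alpha$ and $\sigma>0$. There are no $R,T,C>0$ such that, on the set $\{\varphi\in H^\infty(\R):\|\varphi\|_{H^s}\le R\}$, the maps $S(t)$, $0\le t\le T$, are defined and satisfy \eqref{lip}.
\end{theorem}

Thus, for $1/2<\alpha<1$, well-posedness in the energy space with a bound of the form \eqref{lip} holds if and only if $\alpha\ge3/5$. We do not decide whether a merely continuous flow exists in the energy space for $1/2<\alpha<3/5$. Also, as in \cite{HIKK}, rough solutions are unique as limits of smooth ones. We make no claim of unconditional uniqueness.

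\subsection{Notation}
We fix $\alpha\in(1/2,1)$, and implicit constants may depend on it. We set $\lambda:=\frac{1+\alpha}4\in(\frac14,\frac12)$. All the exponents below are computed from
\begin{equation}\label{num}
\begin{gathered}
\theta:=\lambda-s_\alpha=\alpha-\tfrac12>0,\qquad \nu:=\alpha-\lambda=3\lambda-1>0,\\
s_\alpha=1-\lambda-\tfrac\alpha2,\qquad 2\lambda-\tfrac\alpha2=\tfrac12 .
\end{gathered}
\end{equation}

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $K,M,N,N_j$ denote dyadic numbers $\ge1$. We put $\phi_1=\chi$, $\phi_N=\chi(\cdot/N)-\chi(2\cdot/N)$ for $N\ge2$, and $\tilde\phi_N=\phi_{N/2}+\phi_N+\phi_{2N}$, with $\phi_{1/2}=0$. We write $f_N=\phi_N(D)f$ and $f_{\le N}=\sum_{K\le N}f_K$. When a frequency $N\ge2^8$ has been fixed,
$$
\chi_\flat(\xi):=\chi(2^8\xi/N),\qquad f_\flat:=\chi_\flat(D)f .
$$
The spectrum of a function is the support of its Fourier transform in $x$.

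We denote by $\Pi_m(f,g)$ the bilinear Fourier multiplier with symbol $m(\xi_1,\xi_2)$, normalized by $\Pi_1(f,g)=fg$. Let $\|m\|_\cA=\|\check m\|_{L^1(\R^2)}$. This is an algebra norm, invariant under invertible linear changes of variables. Since
$$
\Pi_m(f,g)(x)=\iint\check m(y_1,y_2)f(x-y_1)g(x-y_2)\,dy_1dy_2,
$$
every H\"older inequality for $fg$ holds for $\Pi_m(f,g)$ with the factor $\|m\|_\cA$. We set $\|m\|_{N_1,N_2}=\|m\,\tilde\phi_{N_1}(\xi_1)\tilde\phi_{N_2}(\xi_2)\|_\cA$.

With $\cL:=\partial_t-i\omega(D)$, equation \eqref{eq} reads $\cL u=(u^2)_x$, and
\begin{equation}\label{leib}
\cL\Pi_m(f,g)=i\Pi_{m\Omega}(f,g)+\Pi_m(\cL f,g)+\Pi_m(f,\cL g).
\end{equation}
Finally, with $q(\xi,\eta):=\int_0^1\omega'(\xi+\tau\eta)\,d\tau$, we have
\begin{equation}\label{res}
\Omega(\xi,\eta)=-\eta\bigl(q(\xi,\eta)-|\eta|^\alpha\bigr).
\end{equation}

\subsection{Function spaces}
Space-time norms are taken on $[0,T]\times\R$ with $0<T\le1$. No constant depends on $T$. We define
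\begin{align*}
\|f\|_{S_N}&=\|f\|_{L^\infty_TL^2_x}+N^{\alpha/2}\|f\|_{L^\infty_xL^2_T}+N^{-\lambda}\|f\|_{L^2_xL^\infty_T},\\
\|f\|_{Y_N}&=\|f\|_{S_N}+N^{-2\lambda}\|\cL f\|_{L^2_{Tx}},\\
\|F\|_{S_N'}&=\inf_{F=F_1+F_2}\bigl(N^{-\alpha/2}\|F_1\|_{L^1_xL^2_T}+N^{\lambda}\|F_2\|_{L^2_xL^1_T}\bigr),
\end{align*}
and
$$
\|f\|_{X^s}^2=\sum_NN^{2s}\|f_N\|_{S_N}^2,\qquad\|f\|_{Y^s}^2=\sum_NN^{2s}\|f_N\|_{Y_N}^2 .
$$
Translations in $x$ and multiplication by bounded functions act boundedly on $S_N$ and $S_N'$. By H\"older's inequality,
\begin{align}
\|fg\|_{L^2_{Tx}}&\le K^\lambda M^{-\alpha/2}\|f\|_{S_K}\|g\|_{S_M},\label{H1}\\
\|fG\|_{S_N'}&\le\min\bigl(K^\lambda N^{-\alpha/2},N^\lambda K^{-\alpha/2}\bigr)\|f\|_{S_K}\|G\|_{L^2_{Tx}}.\label{H2}
\end{align}

\section{Estimates in the strongly nonresonant region}\label{s2}

In this section and the next, $u$ is a smooth solution of \eqref{eq} on $[0,T]$ such that
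\begin{equation}\label{small}
\eps:=\|u\|_{X^{s_\alpha}}\le\eps_0,
\end{equation}
where $\eps_0\le1$ is a small constant depending only on $\alpha$. Since $\theta>0$, summation over frequencies and Bernstein's inequality give
\begin{equation}\label{low}
\|u_{\le N}\|_{L^2_xL^\infty_T}\lesssim\eps N^\theta,\qquad\|u_{\le N}\|_{L^\infty_{Tx}}\lesssim\eps N^{1/2}.
\end{equation}
For $N\ge2^8$ we put
$$
L_N:=\cL-2u_\flat\partial_x .
$$
The main result of this section is that all the interactions not contained in $L_N$ can be removed.

\begin{proposition}\label{p1}
Fix a smooth function $a_0$ supported in $[1/2,2]$. Let $N\ge2^8$ and $a=a_0(\cdot/N)$. There is $g_a\in C^1([0,T];L^2)$, with spectrum in $[N/3,3N]$, such that $u^a:=a(D)u-g_a$ satisfies
\begin{equation}\label{e1}
\|g_a\|_{S_N}+N^{2\lambda}\|g_a\|_{L^2_{Tx}}+\|L_Nu^a\|_{S_N'}\lesssim\eps\sum_{M\gtrsim N}\|u_M\|_{Y_M}.
\end{equation}
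\end{proposition}

We first show that the time derivative contained in the $Y$ norms comes for free from the equation. This is our version of \cite[Lemma 2.2]{MW}.

\begin{lemma}\label{one}
For $s_\alpha\le s\le3$,
\begin{equation}\label{one1}
\Bigl(\sum_KK^{2s-4\lambda}\|\cL u_K\|_{L^2_{Tx}}^2\Bigr)^{1/2}\lesssim\eps\|u\|_{X^s}.
\end{equation}
If $z$ is a smooth solution of $\cL z=2uz_x$, then
\begin{equation}\label{one2}
\|\cL z\|_{L^2_{Tx}}\lesssim\eps\|z\|_{X^{2\lambda}}.
\end{equation}
In particular $\|u\|_{Y^s}\lesssim\|u\|_{X^s}$ and $\|z\|_{Y^{2\lambda}}\lesssim\|z\|_{X^{2\lambda}}$.
\end{lemma}

\begin{proof}
Write $u^2=\sum_Mu_M(u_{\le M}+u_{\le M/2})$. By \eqref{low} and $\theta-\frac\alpha2=2\lambda-1$,
\begin{equation}\label{sq}
\|u_M(u_{\le M}+u_{\le M/2})\|_{L^2_{Tx}}\lesssim\eps M^{2\lambda-1}\|u_M\|_{S_M}.
\end{equation}
Hence
$$
K^{s-2\lambda}\|\cL u_K\|_{L^2_{Tx}}\lesssim\eps\sum_{M\gtrsim K}(K/M)^{s+1-2\lambda}M^s\|u_M\|_{S_M},
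$$
and Young's inequality gives \eqref{one1}.

Next, we have
\begin{equation}\label{zlow}
\|\partial_xz_{\le M}\|_{L^2_xL^\infty_T}\lesssim M^{1-\lambda}\|z\|_{X^{2\lambda}}.
\end{equation}
From \eqref{low}, \eqref{zlow} and \eqref{H1} we obtain
\begin{align*}
\|u_{\le M/8}\partial_xz_M\|_{L^2_{Tx}}&\lesssim\eps M^{2\lambda}\|z_M\|_{S_M},\\
\|u_M\partial_xz_{\le M/8}\|_{L^2_{Tx}}&\lesssim M^{s_\alpha}\|u_M\|_{S_M}\|z\|_{X^{2\lambda}},\\
\|u_K\partial_xz_M\|_{L^2_{Tx}}&\lesssim K^{s_\alpha}\|u_K\|_{S_K}\,M^{2\lambda}\|z_M\|_{S_M}\qquad(K\sim M).
\end{align*}
The terms of the first two kinds have frequencies of order $M$, and we sum them by orthogonality. We sum those of the third kind by the Cauchy--Schwarz inequality. This proves \eqref{one2}.
\end{proof}

The singularity of $\omega$ at the origin will be handled by the following remark.

\begin{lemma}\label{sing}
Let $G\in C_c^\infty(\R^3)$ and $m(\xi,\eta)=G(\xi,\eta,|\eta|^\alpha)$. Then $\|m\|_\cA<\infty$. For each $j$, the inverse Fourier transform in $\eta$ of $\partial_\xi^jm$ is $O(\langle y\rangle^{-1-\alpha})$, uniformly in $\xi$. If moreover $G(\cdot,0,0)=0$, then $\|m\,\chi(\eta/\kappa)\|_\cA\lesssim\kappa^\alpha$ for $0<\kappa\le1$.
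\end{lemma}

\begin{proof}
After subtracting the test function $G(\xi,0,0)\chi(\eta)$, we may assume that $G(\cdot,0,0)=0$. Then $|\partial_\xi^j\partial_\eta^km|\lesssim|\eta|^{\alpha-k}$. A smooth dyadic piece of $\partial_\xi^jm$ on $|\eta|\sim\kappa$ therefore has an inverse Fourier transform of size $O(\kappa^{1+\alpha}\langle x\rangle^{-2}\langle\kappa y\rangle^{-3})$. The three claims follow by summing over dyadic $\kappa$.
\end{proof}

Let $a$ be as in Proposition \ref{p1}. If $\cL z=2uz_x$, as is the case for $z=u$, then
\begin{equation}\label{defb}
L_N\,a(D)z=i\Pi_{b\Omega}(u,z),\qquad
b(\xi_1,\xi_2):=\frac{2\xi_2\bigl[a(\xi_1+\xi_2)-\chi_\flat(\xi_1)a(\xi_2)\bigr]}{\Omega(\xi_1,\xi_2)}.
\end{equation}
Let $b^{\rm sym}$ be the symmetric part of $b$, and set
\begin{equation}\label{defb'}
\tilde a:=-2a/\omega',\qquad b'(\xi_1,\xi_2):=b(\xi_1,\xi_2)-\tilde a(\xi_1)\chi_\flat(\xi_2).
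\end{equation}
The symbols $b$, $b^{\rm sym}$ and $b'$ are supported where $\xi_1+\xi_2\in[N/3,3N]$. We write $N_{\min}$ and $N_{\max}$ for the least and the greatest of $N,N_1,N_2$. Only triples whose two greatest elements are comparable contribute.

\begin{lemma}\label{symb}
We have $\|b^{\rm sym}\|_{N_1,N_2}\lesssim N_{\max}^{-\alpha}$ and
$$
\|b'\|_{N_1,N_2}\lesssim
\begin{cases}N^{-\alpha}(N_2/N)^\alpha&\text{if }N_2\lesssim N,\\
N^{-1}N_2^{1-\alpha}&\text{if }N_2\gg N.\end{cases}
$$
\end{lemma}

\begin{proof}
We separate two regions.

$\bullet$ $N_1,N_2\lesssim N$. Rescale so that $N=1$, which produces the factor $N^{-\alpha}$, and restrict to a fixed bounded set. By the strict convexity of $\omega$ on $\R_+$, the function $\Omega$ is smooth and nonzero away from the lines $\xi_1=0$, $\xi_2=0$ and $\xi_1+\xi_2=0$. The last line does not meet the support of $b$, and the numerator in \eqref{defb} vanishes on the first two. By \eqref{res} and a partition of unity, $b$ is a finite sum of symbols as in Lemma \ref{sing}, with $\eta=\xi_1$ or $\eta=\xi_2$. Furthermore, \eqref{res} gives $b(\xi_1,0)=\tilde a(\xi_1)$, so that $b'(\xi_1,0)=0$. Lemma \ref{sing}, with $\kappa\sim N_2/N$ when $N_2\ll N$, yields both bounds.

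$\bullet$ $N_1\sim N_2\gg N$. With $\xi=\xi_1+\xi_2$, we have
$$
\Omega=\xi\bigl(q(\xi_1,-\xi)-\xi^\alpha\bigr),\qquad b'=b=2\xi_2a(\xi)/\Omega,\qquad b^{\rm sym}=\xi a(\xi)/\Omega .
$$
The factor $q(\xi_1,-\xi)-\xi^\alpha$ is of order $N_2^\alpha$. Thus $b'$ and $b^{\rm sym}$ have sizes $N^{-1}N_2^{1-\alpha}$ and $N_2^{-\alpha}$, and they are smooth on the scale $N_2$ in $\xi_1$ and on the scale $N$ in $\xi$. This gives the bounds.
\end{proof}

For a symbol $m$ supported where $\xi_1+\xi_2\in[N/3,3N]$, we set
\begin{multline*}
Q_m(f,g):=\|\Pi_m(f,g)\|_{S_N}+N^{2\lambda}\|\Pi_m(f,g)\|_{L^2_{Tx}}\\
+\|\Pi_m(\cL f,g)\|_{S_N'}+\|\Pi_m(f,\cL g)\|_{S_N'}.
\end{multline*}
By \eqref{low}, $\|u_\flat\partial_x\Pi_m(f,g)\|_{S_N'}\lesssim\eps N^{2\lambda}\|\Pi_m(f,g)\|_{L^2_{Tx}}$. Hence \eqref{leib} implies
\begin{equation}\label{div}
\|L_N\Pi_m(f,g)-i\Pi_{m\Omega}(f,g)\|_{S_N'}\lesssim Q_m(f,g).
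\end{equation}

\begin{lemma}\label{bil}
For such a symbol,
$$
Q_m(f_{N_1},g_{N_2})\lesssim\|m\|_{N_1,N_2}\,N_{\min}^\lambda N_{\max}^{1/2}\,\|f_{N_1}\|_{Y_{N_1}}\|g_{N_2}\|_{Y_{N_2}}.
$$
\end{lemma}

\begin{proof}
We normalize the three norms on the right to $1$. By symmetry we assume $K:=N_1\le N_2=:M$, and we write $\Pi=\Pi_m(f_K,g_M)$.

$\bullet$ $M\sim N$. Since $\|f_K\|_{L^\infty_{Tx}}\lesssim K^{1/2}$, we have $\|\Pi\|_{S_N}\lesssim K^{1/2}$. By \eqref{H1} and \eqref{H2}, the second and fourth terms of $Q_m$ are $O(N^{2\lambda}K^\lambda N^{-\alpha/2})$, and the third is $O(K^{2\lambda}N^{\lambda-\alpha/2})$. All of these are $O(K^\lambda N^{1/2})$.

$\bullet$ $K\sim M\gg N$. The second term is $O(N^{2\lambda}M^{\lambda-\alpha/2})$, and the last two are $O(M^{2\lambda}N^\lambda M^{-\alpha/2})$. All three are $O(N^\lambda M^{1/2})$. Placing $f_K$ in $L^\infty_{Tx}$, we bound the first two components of $\|\Pi\|_{S_N}$ by $M^{1/2}$. For the third component we use
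$$
\|\Pi\|_{L^1_xL^\infty_T}\lesssim M^{2\lambda},\qquad\|\Pi\|_{L^\infty_{Tx}}\lesssim N\|\Pi\|_{L^\infty_TL^1_x}\lesssim N .
$$
These give $N^{-\lambda}\|\Pi\|_{L^2_xL^\infty_T}\lesssim N^{1/2-\lambda}M^\lambda\le M^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Take $g_a=\Pi_{b^{\rm sym}}(u,u)$. By \eqref{defb} and \eqref{div}, the left-hand side of \eqref{e1} is $\lesssim Q_{b^{\rm sym}}(u,u)$. By Lemmas \ref{one}, \ref{symb} and \ref{bil}, a pair of frequencies $K\le M$ contributes at most
$$
CM^{1/2-\alpha}K^\lambda\cdot\eps K^{-s_\alpha}\|u_M\|_{Y_M}=C\eps(K/M)^\theta\|u_M\|_{Y_M}.
$$
It contributes nothing unless $M\gtrsim N$. We conclude by summing over $K$ and $M$.
\end{proof}

\section{Estimate in the transport region}\label{s3}

We now prove that $L_N$ obeys the same linear estimates as $\cL$, without any loss.

\begin{proposition}\label{p2}
Let $N\ge2^8$, and let $v\in C^1([0,T];L^2)$ be complex-valued with spectrum in $[N/4,4N]$. If $\eps_0$ is small enough, then
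$$
\|v\|_{S_N}\lesssim\|v(0)\|_{L^2}+\|L_Nv\|_{S_N'}.
$$
\end{proposition}

Let $\tilde\omega(\xi)=\omega(\xi)\zeta(\xi/N)$, where $\zeta\in C_c^\infty(0,\infty)$ is real and equals $1$ on $[1/16,16]$. The convolution kernel $k$ of $\tilde\omega(D)$ satisfies $|k(y)|\lesssim_nN^{2+\alpha}\langle Ny\rangle^{-n}$ for all $n$. We set
$$
L'f:=f_t-i\tilde\omega(D)f-2(u_\flat f)_x .
$$
For $v$ as above and $f$ smooth and decaying,
\begin{equation}\label{dual}
\frac d{dt}\langle v,f\rangle_{L^2}=\langle L_Nv,f\rangle_{L^2}+\langle v,L'f\rangle_{L^2}.
\end{equation}
The first step is to construct approximate plane waves for $L'$, with frequencies in $J:=[N/8,8N]$.

\begin{lemma}\label{phase}
There are a smooth function $\psi(t,x,\xi)$ on $[0,T]\times\R\times J$ and bounded functions $W_1(t,x),W_2(t,x)\ge0$ with the following properties. The function
$$
E:=\exp\bigl(ix\xi+it\omega(\xi)+\psi\bigr)
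$$
satisfies $L'E=rE$ for some function $r(t,x,\xi)$. For all $j\ge0$,
\begin{gather}
|(N\partial_\xi)^j\re\psi|+N^{-1}|(N\partial_\xi)^j\psi_x|+N^{-1-\alpha}|(N\partial_\xi)^j\psi_t|\lesssim_j\eps,\label{psi}\\
|(N\partial_\xi)^jr|\lesssim_jW_1+W_2.\label{err}
\end{gather}
Finally,
\begin{equation}\label{W}
\|W_1\|_{L^1_xL^\infty_T}\lesssim\eps^2N^\alpha,\qquad\|W_2\|_{L^2_{Tx}}\lesssim\eps^2N^{\alpha/2-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in J$ let
$$
p(\xi,\eta):=-2i\,\frac{(\xi+\eta)\chi_\flat(\eta)}{q(\xi,\eta)-|\eta|^\alpha}.
$$
On the support of the numerator, the denominator is of order $N^\alpha$. We want
\begin{equation}\label{dpsi}
\psi_x=p(\xi,D)u,\qquad\psi_t=p(\xi,D)(|D|^\alpha u+u^2).
\end{equation}
These two equations are compatible by \eqref{eq}, so they determine $\psi$ up to a function of $\xi$. Let $p_o$ be the odd part of $p$ in $\eta$, and let $p_1=p_o/(i\eta)$. Since $p$ is purely imaginary, $\re\,p(\xi,D)f=\partial_xp_1(\xi,D)f$ for real $f$, and $p_1(\xi,D)f$ is real. We may therefore fix $\psi$ by requiring
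$$
\re\psi=p_1(\xi,D)u,\qquad\im\psi(0,0,\xi)=0 .
$$

After rescaling, the symbols $N^{\alpha-1}p$, $N^{-1}|\eta|^\alpha p$ and $N^\alpha p_1$ are of the type considered in Lemma \ref{sing}. So the corresponding operators, and their derivatives $(N\partial_\xi)^j$, are dominated pointwise by
$$
\cM f:=\bigl(N\langle N\cdot\rangle^{-1-\alpha}\bigr)*|f| .
$$
They take the same value on $u$ and on $u_{\le N}$. In particular,
\begin{equation}\label{psix}
|(N\partial_\xi)^j\psi_x|\lesssim_jN^{1-\alpha}\cM u_{\le N}.
\end{equation}
Now $\cM u_{\le N}\lesssim\eps N^{1/2}\le\eps N^\alpha$ and $\cM(u^2)\lesssim\eps^2N\le\eps N^{2\alpha}$. This proves \eqref{psi}.

Put $\Delta=\psi(t,x-y,\xi)-\psi(t,x,\xi)$. Then
\begin{align*}
iE^{-1}\tilde\omega(D)E&=i\int k(y)e^{-iy\xi}e^\Delta\,dy\\
&=i\omega(\xi)+q(\xi,D)\psi_x+i\int k(y)e^{-iy\xi}(e^\Delta-1-\Delta)\,dy,
\end{align*}
and $2E^{-1}(u_\flat E)_x=2i(\xi+D)u_\flat+2u_\flat\psi_x$. By \eqref{dpsi} and the choice of $p$, the terms of $E^{-1}L'E$ that are linear in $u$ cancel. What remains is
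$$
r=p(\xi,D)(u^2)-2u_\flat\psi_x-i\int k(y)e^{-iy\xi}(e^\Delta-1-\Delta)\,dy .
$$
We have $e^\Delta-1-\Delta=\Delta^2\int_0^1(1-\tau)e^{\tau\Delta}d\tau$, and $\re\Delta$ is bounded. So \eqref{psi} and \eqref{psix} give
$$
|(N\partial_\xi)^j(e^\Delta-1-\Delta)|\lesssim_j\langle Ny\rangle^{j+2}N^{-2\alpha}\int_0^1(\cM u_{\le N})^2(x-\tau y)\,d\tau .
$$
Since also $|u_\flat|\lesssim\cM u_{\le N}$, the bound \eqref{err} holds with
\begin{align*}
W_1&=N^{1-\alpha}\Bigl[\cM(u_{\le N}^2)+(\cM u_{\le N})^2+\int_\R\int_0^1\frac{N(\cM u_{\le N})^2(x-\tau y)}{\langle Ny\rangle^2}\,d\tau\,dy\Bigr],\\
W_2&=N^{1-\alpha}\cM(u^2-u_{\le N}^2).
\end{align*}
By \eqref{low}, $\|W_1\|_{L^1_xL^\infty_T}\lesssim\eps^2N^{1-\alpha+2\theta}$. Summing \eqref{sq} over $M>N$, we get $\|W_2\|_{L^2_{Tx}}\lesssim\eps^2N^{2\lambda-\alpha-s_\alpha}$. In view of \eqref{num}, this is \eqref{W}.
\end{proof}

We call \emph{amplitude} a function $\fa(t,x,\xi)$ that is measurable in $(t,x)$, smooth in $\xi\in\R$, supported in $\xi\in J$, and such that $|(N\partial_\xi)^j\fa|\lesssim1$ for $j\le4$. We define
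$$
\cT_\fa(t)h(x):=\frac1{\sqrt{2\pi}}\int E(t,x,\xi)\,\fa(t,x,\xi)\,h(\xi)\,d\xi .
$$

\begin{lemma}\label{osc}
If $\eps_0$ is small enough, then for any amplitudes $\fa$ and $\fb$,
\begin{gather}
\|\cT_\fa h\|_{S_N}\lesssim\|h\|_{L^2},\label{hom}\\
\Bigl\|\cT_\fa(t)\int_0^t\cT_\fb(t')^*F(t')\,dt'\Bigr\|_{S_N}\lesssim\|F\|_{S_N'}.\label{inhom}
\end{gather}
\end{lemma}

\begin{proof}
The kernel $\mathcal K(t,x;t',x')$ of $\cT_\fa(t)\cT_\fb(t')^*$ is an integral over $J$ with phase
$$
\Phi(\xi)=(x-x')\xi+(t-t')\omega(\xi)+\im\bigl(\psi(t,x,\xi)-\psi(t',x',\xi)\bigr).
$$
By \eqref{psi}, the factors $e^{\re\psi}$ can be absorbed in the amplitudes. Set
$$
\rho=N|x-x'|+N^{1+\alpha}|t-t'| .
$$
Again by \eqref{psi}, the derivatives $(N\partial_\xi)^j$ of the last term of $\Phi$ are $O_j(\eps\rho)$. Let $\Gamma$ be the cone where $(x-x')(t-t')<0$ and
$$
10^{-2}N^\alpha|t-t'|\le|x-x'|\le10^2N^\alpha|t-t'| .
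$$
For small $\eps_0$ we have $|N\Phi'|\gtrsim\rho$ outside $\Gamma$, and $|N^2\Phi''|\gtrsim\rho$ in $\Gamma$. Integration by parts and van der Corput's lemma give
\begin{equation}\label{ker}
|\mathcal K|\lesssim N\langle\rho\rangle^{-4}+N\langle\rho\rangle^{-1/2}\mathbf 1_\Gamma .
\end{equation}

Take $\fb=\fa$. Schur's test at $t=t'$ and the $TT^*$ argument give the $L^\infty_TL^2_x$ bound in \eqref{hom}. At $x=x'$ the integral in time of the right-hand side of \eqref{ker} is $O(N^{-\alpha})$, which gives the $L^\infty_xL^2_T$ bound. Since $T\le1$, the function $\sup_{t,t'}|\mathcal K|$ is dominated by a function of $x-x'$ whose integral is
\begin{equation}\label{max}
\lesssim1+\int_{|y|\lesssim N^\alpha}N^{1/2}|y|^{-1/2}\,dy\lesssim N^{2\lambda}.
\end{equation}
This gives the $L^2_xL^\infty_T$ bound and proves \eqref{hom}.

The operator in \eqref{inhom} has kernel $\mathbf 1_{t'<t}\mathcal K$. Its bound from $S_N'$ to $L^\infty_TL^2_x$ follows from \eqref{hom} and duality. By \eqref{max}, it maps $L^2_xL^1_T$ to $L^2_xL^\infty_T$ with norm $O(N^{2\lambda})$.

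Now let $F\in L^1_xL^2_T$. In $\Gamma$, the conditions $t'<t$ and $x<x'$ are equivalent. Hence
$$
\mathbf 1_{t'<t}\mathcal K=\mathbf 1_{x<x'}\mathcal K+\mathcal K_0,\qquad|\mathcal K_0|\lesssim N\langle\rho\rangle^{-4}.
$$
By Young's inequality, $\mathcal K_0$ maps $L^1_xL^2_T$ to $L^\infty_xL^2_T$ with norm $O(N^{-\alpha})$, and to $L^2_xL^\infty_T$ with norm $O(N^{-\alpha/2})$. Both bounds are sufficient. For fixed $x'$ we have $\int_0^T\mathcal KF(t',x')\,dt'=\cT_\fa h_{x'}$, where
$$
\|h_{x'}\|_{L^2}\lesssim N^{-\alpha/2}\|F(\cdot,x')\|_{L^2_T}
$$
by the dual of the $L^2_T$ bound for $\cT_\fb$ at the point $x'$. The contribution of $\mathbf 1_{x<x'}\mathcal K$ is $\int\mathbf 1_{x<x'}\cT_\fa h_{x'}\,dx'$. By \eqref{hom} and Minkowski's inequality, its $S_N$ norm is $\lesssim N^{-\alpha/2}\|F\|_{L^1_xL^2_T}$.

The same argument applies to the kernel $\mathbf 1_{t'>t}\mathcal K$, with $\fa$ and $\fb$ exchanged. The adjoint of its bound from $L^1_xL^2_T$ to $L^2_xL^\infty_T$ is the one remaining estimate, from $L^2_xL^1_T$ to $L^\infty_xL^2_T$.
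\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
Take $\fa=\zeta_0(\xi/N)$, where $\zeta_0\in C_c^\infty(1/8,8)$ is real and equals $1$ on $[1/4,4]$. The kernel of $\cT_\fa(t)\cT_\fa(t)^*-\zeta_0^2(D/N)$ is
$$
\frac1{2\pi}\int_0^1\!\!\int e^{i(x-x')\xi+\tau Z}Z\,\zeta_0^2(\xi/N)\,d\xi\,d\tau,\qquad Z=\psi(t,x,\xi)+\overline{\psi(t,x',\xi)} .
$$
By \eqref{psi} and four integrations by parts, it is $O(\eps N\langle N(x-x')\rangle^{-3})$ uniformly in $t$. Therefore
\begin{equation}\label{id}
\|v-\cT_\fa\cT_\fa^*v\|_{S_N}\lesssim\eps\|v\|_{S_N}.
\end{equation}

Let $W=W_1+W_2$ and $\fb=\fa r/W$, with $\fb=0$ where $W=0$. By \eqref{err}, $\fb$ is an amplitude, and $L'\cT_\fa h=W\cT_\fb h$. For $h\in C_c^\infty$, the function $\cT_\fa h$ and its first derivatives decay rapidly in $x$, by nonstationary phase. We may thus take $f=\cT_\fa h$ in \eqref{dual}, and we obtain
$$
\cT_\fa(t)^*v(t)=\cT_\fa(0)^*v(0)+\int_0^t\bigl(\cT_\fa^*L_Nv+\cT_\fb^*(Wv)\bigr)\,dt' .
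$$
By \eqref{W}, H\"older's inequality and \eqref{H2}, we have $\|Wv\|_{S_N'}\lesssim\eps^2\|v\|_{S_N}$. Lemma \ref{osc} and \eqref{id} now give
$$
\|v\|_{S_N}\lesssim\|v(0)\|_{L^2}+\|L_Nv\|_{S_N'}+\eps\|v\|_{S_N}.
$$
The last term is finite, and it is absorbed when $\eps_0$ is small.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

We use the classical theory given by the energy method (see \cite{BS,ABFS,LPS}). For $s\ge2$ and $\varphi\in H^s$, equation \eqref{eq} has a unique solution in $C_tH^s$, which depends continuously on $\varphi$. This solution persists as long as its $H^2$ norm stays bounded.

\subsection{A priori bound on the solutions}
Let $u$ be a smooth solution satisfying \eqref{small}, and let $s_\alpha\le s\le3$. For $N\ge2^8$ take $a=\phi_N\mathbf 1_{\xi>0}$, so that $u_N=2\re(u^a+g_a)$. Propositions \ref{p1} and \ref{p2} give
$$
\|u_N\|_{S_N}\lesssim\|u_N(0)\|_{L^2}+\eps\sum_{M\gtrsim N}\|u_M\|_{Y_M}.
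$$
For $N<2^8$ and any smooth $f$, we have
\begin{equation}\label{lowfreq}
\|f_N\|_{S_N}\lesssim\|f_N(0)\|_{L^2}+\|\cL f_N\|_{L^2_{Tx}}.
\end{equation}
This follows from Duhamel's formula, Bernstein's inequality and the bound $\sup_t|f_N|\le|f_N(0)|+\int_0^T|\partial_tf_N|\,dt$.

Since $s>0$, we can sum over $N$. Lemma \ref{one} then yields $\|u\|_{X^s}\lesssim\|u(0)\|_{H^s}+\eps\|u\|_{X^s}$. For $\eps_0$ small, we conclude that
\begin{equation}\label{apriori}
\|u\|_{X^s}\lesssim\|u(0)\|_{H^s},\qquad s_\alpha\le s\le3 .
\end{equation}

For a smooth solution, the $X^{s_\alpha}$ norm on $[0,T]$ is continuous in $T$, and its limit as $T\to0$ is $\lesssim\|u(0)\|_{H^{s_\alpha}}$. We run a continuity argument on \eqref{apriori} with $s=s_\alpha$, and use the case $s=2$ to continue the solution. This produces $\eps_1>0$ with the following property. Every smooth datum in
$$
\mathcal B:=\{\varphi:\|\varphi\|_{H^{s_\alpha}}\le\eps_1\}
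$$
generates a smooth solution on $[0,1]$, which satisfies \eqref{small} and \eqref{apriori} with $T=1$.

\subsection{The Lipschitz bound and the continuity of the flow}
We need an estimate for the linearized equation, written for a primitive of the unknown. It is proved in the appendix.

\begin{proposition}\label{p3}
Let $u$ be a smooth solution satisfying \eqref{small}, with $\eps_0$ small enough. Every real-valued smooth solution of $\cL z=2uz_x$ satisfies
$$
\|z\|_{X^{2\lambda}}\lesssim\|z(0)\|_{H^{2\lambda}}.
$$
\end{proposition}

Let $\varphi_0,\varphi_1\in\mathcal B\cap H^\infty$ with $\varphi_1-\varphi_0=\partial_xz_0$ and $z_0\in H^\infty$. For $\mu\in[0,1]$, let $u^{(\mu)}$ be the solution with datum $\varphi_0+\mu\partial_xz_0\in\mathcal B$. Energy estimates on difference quotients show that $u^{(\mu)}$ is $C^1$ in $\mu$ with values in every $C([0,1];H^k)$. The derivative $w=\partial_\mu u^{(\mu)}$ solves $\cL w=2(u^{(\mu)}w)_x$. Define $z$ by $\cL z=2u^{(\mu)}w$ and $z(0)=z_0$. Then $z_x=w$, so Proposition \ref{p3} applies to $z$. Integration in $\mu$ gives \eqref{lip} for $0\le t\le1$, with $\sigma=2\lambda$.

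We pass to rough data by a Bona--Smith argument \cite{BS}. Let $s_\alpha\le s\le2$ and $\varphi\in\mathcal B\cap H^s$. Put $u^N=S(\cdot)\varphi_{\le N}$ and
$$
e_N:=\sum_{K\le2N}(K/N)^{3-s}K^s\|\phi_K(D)\varphi\|_{L^2}.
$$
The map $\varphi\mapsto(e_N)$ is Lipschitz from $H^s$ to $\ell^2$. By \eqref{lip} and \eqref{apriori},
$$
\|u^{2N}-u^N\|_{L^\infty_tH^{2\lambda-1}}\lesssim N^{2\lambda-1-s}e_N,\qquad
\|u^{2N}-u^N\|_{L^\infty_tH^3}\lesssim N^{3-s}e_N .
$$
It follows that
$$
K^s\|\phi_K(D)(u^{2N}-u^N)\|_{L^\infty_tL^2}\lesssim\min\bigl((K/N)^{s+1-2\lambda},(N/K)^{3-s}\bigr)e_N .
$$
Both exponents are positive. So for $M>N$, Young's inequality gives
$$
\|u^M-u^N\|_{L^\infty_tH^s}^2\lesssim\sum_{K\ge N}e_K^2 .
$$
The right-hand side tends to $0$ as $N\to\infty$, uniformly for $\varphi$ in a compact subset of $H^s$. Each map $\varphi\mapsto u^N$ is continuous by the classical theory. Hence $u^N$ converges in $C([0,1];H^s)$ to a solution of \eqref{eq} that depends continuously on $\varphi$. For $\varphi\in H^2$ it is the classical solution. The bound \eqref{lip} passes to the limit by Fatou's lemma. The case $s>2$ follows from the case $s=2$ and the classical theory.

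It remains to remove the smallness. Equation \eqref{eq} is invariant under the dilation $u\mapsto\mu^\alpha u(\mu^{1+\alpha}t,\mu x)$, and
$$
\|\mu^\alpha\varphi(\mu\cdot)\|_{H^{s_\alpha}}\le\mu^\theta\|\varphi\|_{H^{s_\alpha}},\qquad0<\mu\le1 .
$$
We choose $\mu$ with $\mu^\theta R\le\eps_1$ and take $T=\mu^{1+\alpha}$. The symmetry $(t,x)\mapsto(-t,-x)$ takes care of negative times. This proves Theorem \ref{th2}.\qed

\subsection{Proof of Theorem \ref{th1}}
The Gagliardo--Nirenberg inequality gives
$$
\|u\|_{L^3}^3\lesssim\|u\|_{L^2}^{3-1/\alpha}\,\||D|^{\alpha/2}u\|_{L^2}^{1/\alpha}.
$$
Since $1/\alpha<2$, the quantities \eqref{cons} bound the $H^{\alpha/2}$ norm of a smooth solution in terms of its initial $H^{\alpha/2}$ norm. The condition $\alpha\ge3/5$ is the same as $\alpha/2\ge s_\alpha$. So Theorem \ref{th2} can be iterated, with a time step that is uniform on bounded subsets of $H^{\alpha/2}$. The quantities \eqref{cons} are continuous on $H^{\alpha/2}$, and are therefore conserved by the extended flow.\qed

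\section{Proof of Theorem \ref{th3}}

The mechanism is the dependence of the phase of a wave train on its amplitude, as in \cite{KPV2,CCT}. We argue by contradiction and suppose that $R,T,C$ exist. Write $\|f\|_*=\|\partial_x^{-1}f\|_{H^\sigma}$.

\subsection{A consequence of the Lipschitz bound}
Let $t_0\le T$, and let $v\in C^\infty([0,t_0];H^\infty)$ be real-valued with $\|v(t)\|_{H^s}\le R/2$. Suppose that $f=\cL v-(v^2)_x$ satisfies $\partial_x^{-1}f\in C([0,t_0];H^\infty)$. We claim that
\begin{equation}\label{fan}
\|v(t_0)-S(t_0)v(0)\|_*\le C\int_0^{t_0}\|f\|_*\,dt .
\end{equation}

This is the usual telescoping argument of numerical analysis. Put $t^k=kt_0/n$ and $w_k(t)=v(t^k+t)-S(t)v(t^k)$. By the classical theory, $w_k=O(1/n)$ on $[0,t_0/n]$ in every Sobolev norm, uniformly in $k$. Duhamel's formula then gives
$$
\|w_k(t_0/n)\|_*\le\int_{t^k}^{t^{k+1}}\|f\|_*\,dt+O(n^{-2}).
$$
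For large $n$, both $v(t^{k+1})$ and $S(t_0/n)v(t^k)$ lie in the ball of radius $R$ of $H^s$. We apply $S(t_0-t^{k+1})$ to them, use \eqref{lip}, sum over $k$, and let $n\to\infty$. This proves \eqref{fan}.

\subsection{Approximate solutions}
Since $s<s_\alpha$, we can choose $\kappa$ with
$$
0<2s+2\alpha-1<\kappa<\tfrac{1+\alpha}2 .
$$
For large $N$, set $\delta=N^{-\kappa}$ and $\ell=\delta^{-1}\log N$. Let
$$
c_0=\frac2{1+\alpha},\qquad c_2=\frac1{1-2^\alpha},\qquad c_3=\frac{2c_2}{1-3^\alpha},\qquad\gamma=2(c_0+c_2).
$$
Since $2^\alpha-1<\alpha<\frac{1+\alpha}2$, we have $\gamma\ne0$. Fix a real function $g\neq0$ with $\hat g\in C_c^\infty$, and put
$$
A(\tau,y)=g(y)e^{i\gamma\tau g(y)^2},\qquad\text{so that}\quad A_\tau=i\gamma|A|^2A .
$$
Fix also $\tau_0,h>0$. For $j=0,1$ let $y_j=\ell^{-1}(x+(1+\alpha)t)+jh$ and
$$
A_j=\chi(100D)\bigl[A(\delta^2t,y_j)\bigr],\qquad m_j=c_0\Bigl(1+\frac{|D|^\alpha}{1+\alpha}\Bigr)\bigl[g(y_j)^2\bigr].
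$$
With $\vartheta=x+t$, we define the modulated Stokes expansions
$$
U_j=2\re\bigl(\delta A_je^{i\vartheta}+c_2\delta^2A_j^2e^{2i\vartheta}+c_3\delta^3A_j^3e^{3i\vartheta}\bigr)+\delta^2m_j,\qquad0\le t\le\tau_0\delta^{-2}.
$$

The cutoff $\chi(100D)$ only produces errors smaller than any power of $\ell^{-1}$. It ensures that
$$
\cL U_j-(U_j^2)_x=\sum_{|n|\le6}F_ne^{in\vartheta},
$$
where $F_{-n}=\overline{F_n}$ and each $F_n$ has spectrum in $[-1/4,1/4]$. Let $\mathcal O(\mu)$ denote a function whose $L^2$ norm is $O(\mu\ell^{1/2})$. A Taylor expansion of $\omega$ at the points $1$, $2$ and $3$ gives
\begin{align*}
F_1&=i\delta^3(\gamma-2c_0-2c_2)|A_j|^2A_j+\mathcal O(\delta\ell^{-2}+\delta^3\ell^{-\alpha}+\delta^4),\\
F_2&=2i\delta^2\bigl(c_2(1-2^\alpha)-1\bigr)A_j^2+\mathcal O(\delta^2\ell^{-1}+\delta^4),\\
F_3&=3i\delta^3\bigl(c_3(1-3^\alpha)-2c_2\bigr)A_j^3+\mathcal O(\delta^4),
\end{align*}
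and $F_n=\mathcal O(\delta^4)$ for $n\ge4$. The three explicit terms vanish by our choice of constants. For the mean flow we find
$$
F_0=\partial_x\Bigl[\delta^2\bigl((1+\alpha-|D|^\alpha)m_j-2|A_j|^2\bigr)+\mathcal O(\delta^4)\Bigr]=\partial_x\mathcal O(\delta^2\ell^{-2\alpha}+\delta^4).
$$
Since $\ell^{-1}=o(\delta)$ and $2\alpha>1$, we obtain, uniformly in $t$,
\begin{equation}\label{resid}
\|\partial_x^{-1}(\cL U_j-(U_j^2)_x)\|_{L^2}=o(\delta^3\ell^{1/2}).
\end{equation}

\subsection{The contradiction}
Let $v_j(t,x)=N^\alpha U_j(N^{1+\alpha}t,Nx)$ and $t_0=\tau_0\delta^{-2}N^{-1-\alpha}$. By the choice of $\kappa$, as $N\to\infty$,
$$
t_0\to0,\qquad\sup_{0\le t\le t_0}\|v_j(t)\|_{H^s}\lesssim N^{s+\alpha-1/2}\delta\ell^{1/2}\to0 .
$$
So \eqref{fan} applies to $v_0$ and $v_1$, and \eqref{lip} applies to their initial data. In the variables of $U_j$, the norm $\|\cdot\|_*$ is a constant multiple of
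$$
\|f\|_{*,N}:=\bigl\||D|^{-1}(N^{-2}+D^2)^{\sigma/2}f\bigr\|_{L^2}.
$$
Using \eqref{resid}, we deduce that
\begin{equation}\label{contra}
\|(U_1-U_0)(\tau_0\delta^{-2})\|_{*,N}\le C\|(U_1-U_0)(0)\|_{*,N}+o(\delta\ell^{1/2}).
\end{equation}

The Fourier transform of $m_1-m_0$ is $O(\ell^2|\xi|)$ and is supported in $|\xi|\lesssim\ell^{-1}$. Therefore
$$
\delta^2\|m_1-m_0\|_{*,N}\lesssim\delta^2\ell^{3/2}(N^{-1}+\ell^{-1})^\sigma=o(\delta\ell^{1/2}).
$$
The second and third harmonics also contribute $o(\delta\ell^{1/2})$. The first harmonic concentrates at $\xi=\pm1$, where the weight of $\|\cdot\|_{*,N}$ tends to $1$. Dividing \eqref{contra} by $\delta\ell^{1/2}$ and letting $N\to\infty$, we get
$$
\|A(\tau_0,\cdot+h)-A(\tau_0,\cdot)\|_{L^2}\le C\|g(\cdot+h)-g\|_{L^2}.
$$
We divide by $h$ and let $h\to0$. This yields
$$
\|g'\|_{L^2}^2+4\gamma^2\tau_0^2\|g^2g'\|_{L^2}^2\le C^2\|g'\|_{L^2}^2,
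$$
which is false for large $\tau_0$.\qed

\section{Appendix: Proof of Proposition \ref{p3}}

We follow Sections \ref{s2} and \ref{s3}. The new difficulty is the interaction of a high frequency of $u$ with a low frequency of $z$, because $z$ is measured in a higher norm than $u$. To leading order, the normal form of this interaction is the product $z_\flat\,\tilde a(D)u$. We replace its second factor by the corrected unknown of Proposition \ref{p1}, which almost solves $L_Nv=0$.

Set $Z=\|z\|_{X^{2\lambda}}$ and
$$
d_M=M^{2\lambda}\|z_M\|_{Y_M},\qquad\beta_N=N^{s_\alpha}\sum_{M\gtrsim N}\|u_M\|_{Y_M}.
$$
By Lemma \ref{one} and since $s_\alpha>0$, we have $\|d\|_{\ell^2}\lesssim Z$ and $\|\beta\|_{\ell^2}\lesssim\eps$.

Let $N\ge2^8$ and $a=\phi_N\mathbf 1_{\xi>0}$, and define $\tilde a$ and $b'$ by \eqref{defb'}. Proposition \ref{p1} applies to the symbol $N^\alpha\tilde a$. As $\alpha+s_\alpha=\lambda+\frac12$, it gives a decomposition $\tilde a(D)u=U+G$, with both spectra in $[N/3,3N]$, such that
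\begin{equation}\label{UG}
\|U\|_{S_N}+\|L_NU\|_{S_N'}+N^{2\lambda}\|G\|_{L^2_{Tx}}\lesssim N^{-\lambda-1/2}\beta_N .
\end{equation}
We will apply Proposition \ref{p2} to
$$
v:=a(D)z-\Pi_{b'}(u,z)-Uz_\flat ,
$$
whose spectrum lies in $[N/4,4N]$. By \eqref{defb} and \eqref{leib},
\begin{align*}
L_N\,a(D)z&=i\Pi_{b'\Omega}(u,z)+i\Pi_\Omega(U+G,z_\flat),\\
L_N(Uz_\flat)&=i\Pi_\Omega(U,z_\flat)+z_\flat L_NU+U\cL z_\flat-2u_\flat U\partial_xz_\flat .
\end{align*}
Consequently,
\begin{multline}\label{Lv}
L_Nv=\bigl[i\Pi_{b'\Omega}(u,z)-L_N\Pi_{b'}(u,z)\bigr]\\
-z_\flat L_NU-U\cL z_\flat+2u_\flat U\partial_xz_\flat+i\Pi_\Omega(G,z_\flat).
\end{multline}
We estimate these terms in turn, along with the two corrections in $v$.

$\bullet$ By \eqref{div}, the quantity $Q_{b'}(u,z)$ controls the $S_N'$ norm of the bracket. It also controls $\|\Pi_{b'}(u,z)\|_{S_N}$. Lemmas \ref{symb} and \ref{bil} give
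$$
N^{2\lambda}Q_{b'}(u_{N_1},z_{N_2})\lesssim
\begin{cases}\eps\,(N_1/N)^\theta(N_2/N)^\nu d_{N_2}&\text{if }N_1,N_2\lesssim N,\\
\eps\,(N/N_2)^\nu d_{N_2}&\text{if }N_1\sim N_2\gg N.\end{cases}
$$
In the first case we used that $N_{\min}\sim N_1N_2/N$. Hence
$$
N^{2\lambda}Q_{b'}(u,z)\lesssim\eps\sum_M\min(M/N,N/M)^\nu d_M .
$$

$\bullet$ Since $2\lambda>1/2$, we have $\|z_\flat\|_{L^\infty_{Tx}}\lesssim Z$. By \eqref{UG},
$$
N^{2\lambda}\bigl(\|Uz_\flat\|_{S_N}+\|z_\flat L_NU\|_{S_N'}\bigr)\lesssim N^{\lambda-1/2}\beta_NZ\le\beta_NZ .
$$

$\bullet$ By \eqref{H2}, \eqref{one2} and \eqref{UG},
$$
N^{2\lambda}\|U\cL z_\flat\|_{S_N'}\lesssim N^{2\lambda}N^{\lambda-\alpha/2}N^{-\lambda-1/2}\beta_NZ=\beta_NZ .
$$

$\bullet$ We place $U$ in $L^\infty_xL^2_T$, and $u_\flat$ and $\partial_xz_\flat$ in $L^2_xL^\infty_T$. By \eqref{low}, \eqref{zlow} and \eqref{UG},
$$
N^{2\lambda}\|u_\flat U\partial_xz_\flat\|_{S_N'}\lesssim N^{2\lambda-\alpha}N^\theta N^{1-\lambda}N^{-\lambda-1/2}\beta_NZ=\beta_NZ .
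$$

$\bullet$ By \eqref{res} and Lemma \ref{sing}, on the spectra of $G$ and $z_\flat$ the symbol $\Omega/\xi_2$ coincides with a symbol of $\cA$ norm $O(N^\alpha)$. Thus \eqref{zlow} and \eqref{UG} give
$$
N^{2\lambda}\|\Pi_\Omega(G,z_\flat)\|_{S_N'}\lesssim N^{-\alpha/2}N^\alpha N^{1-\lambda}N^{-\lambda-1/2}\beta_NZ=\beta_NZ .
$$

We insert these bounds in \eqref{Lv} and apply Proposition \ref{p2}. Since $z_N=2\re a(D)z$, we obtain
$$
N^{2\lambda}\|z_N\|_{S_N}\lesssim N^{2\lambda}\|z_N(0)\|_{L^2}+\beta_NZ+\eps\sum_M\min(M/N,N/M)^\nu d_M .
$$
The frequencies $N<2^8$ are handled by \eqref{lowfreq} and \eqref{one2}. Taking the $\ell^2$ norm in $N$, we arrive at $Z\lesssim\|z(0)\|_{H^{2\lambda}}+\eps Z$. This proves the proposition when $\eps_0$ is small.\qed

\end{document}
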